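\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\h}{\mathsf h}\newcommand{\n}{\mathbf n}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\begin{document}
\title{The random singlet law for the XX chain\\ in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\renewcommand{\thefootnote}{}
\footnotetext{\emph{AMS subject classification:} 82B44; 60K37, 60G50, 60J80}
\footnotetext{\emph{Key words and phrases:} random spin chain, random singlet
phase, exponential functional, associated random walk, Brownian meander}}

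\begin{abstract}
We study the ground state of the antiferromagnetic XX chain with independent
random couplings. Fisher predicted in 1994 that its mean spin correlations
decay like $r^{-2}$, however weak the disorder. Hoyos, Vieira, Laflorencie and
Miranda predicted in 2007 that the longitudinal amplitude is the universal
number $-1/12$. We prove both predictions for bounded couplings under a
logarithmic moment condition. We also show that the mean is carried by a
fraction of order $r^{-2}$ of strongly correlated pairs. The method comes from
branching processes in random environment. Given the couplings, the
correlations are controlled by exponential functionals of an associated random
walk, and the exponent $2$ is the sum of four critical survival exponents $1/2$.
\end{abstract}

\section{Introduction and main results}

Antiferromagnetic spin chains with random couplings were treated by Ma,
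Dasgupta and Hu (1979) \cite{MDH} with a decimation procedure, which repeatedly
freezes the most strongly coupled pair of spins into a singlet. Fisher (1994)
\cite{Fi} solved the resulting flow and argued that it is asymptotically exact.
In the \emph{random singlet phase} that he described, two spins at a large
distance $r$ are typically almost uncorrelated. With probability of order
$r^{-2}$, however, they are strongly correlated, and so all mean correlations
decay like $r^{-2}$. We prove this law for the XX chain.

We begin with the model. Let $(J_x)_{x\in\Z}$ be independent and identically
distributed with
\begin{equation}\label{ass}
 J_0\in(0,1],\qquad \varsigma^2:=\operatorname{Var}(\log J_0)\in(0,\infty).
\end{equation}
The bound $1$ is only a choice of units. Examples are the uniform law on
$(0,1]$ and all two-point laws. Let $\sigma^1,\sigma^2,\sigma^3$ be the Pauli
matrices, put $s^i=\sigma^i/2$, and consider
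\[
 \mathcal H_N=\sum_{x=-2N}^{2N-2}J_x\bigl(s^1_xs^1_{x+1}+s^2_xs^2_{x+1}\bigr).
\]
This operator has a unique ground state $\la\cdot\ra_N$. For $r\ge1$ the limits
\[
 G_i(r):=\lim_{N\to\infty}\la s^i_0s^i_r\ra_N
\]
exist almost surely, see Section~\ref{s:green}. We call $G_3$ the
\emph{longitudinal} and $G_1=G_2$ the \emph{transverse} correlation. The
symbols $\P$ and $\E$ refer to the couplings. The \emph{associated random walk}
is defined by
\[
 S_0=0,\qquad S_{x+1}-S_x=(-1)^{x+1}\log J_x,\qquad x\in\Z,
\]
and is interpolated linearly. Its local minima lie at even sites and its local
maxima at odd sites.

Our approach is modelled on B\"oinghoff and Hutzenthaler \cite{BH}. They show
that, given the environment, a branching diffusion has a linear fractional
log-Laplace transform whose coefficient is an exponential functional of the
associated Brownian motion. Survival probabilities, and the process conditioned
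on survival, are then found by averaging a function of the reciprocal of this
functional. The Green function of the XX chain has the same structure. For
integers $\nu\ge0$ let
\[
 A_\nu:=\sum_{-\nu\le x\le0,\ x\text{ even}}e^{-2S_x},\qquad
 B_\nu:=\sum_{-\nu\le x\le0,\ x\text{ odd}}e^{2S_x}.
\]
If $r$ is odd, a tilde marks a quantity computed from the reflected couplings
$\tilde J_x=J_{r-1-x}$. In particular $\tilde S_x=S_r-S_{r-x}$.

\begin{proposition}\label{p:formula}
Assume \eqref{ass}. If $r$ is even, then $G_3(r)=0$. If $r$ is odd, then
$G_3(r)=-u_r^2/4$, where $u_r\in[0,1]$ is given by
\begin{equation}\label{formula}
 u_r=\frac2\pi\int_0^\infty\frac{e^{S_r}}{D(y)}\,dy,\qquad
 D(y)=1+\sum_{k\ge1}\ \sum_{0\le i_1<j_1<\dots<i_k<j_k\le r}\
 \prod_{l=1}^kv_{i_lj_l}.
\end{equation}
Here the $i_l$ are even, the $j_l$ are odd, and
\[
 v_{ij}=y^2e^{2S_r}\cdot\alpha_ie^{-2S_i}\cdot
        \tilde\alpha_{r-j}e^{-2\tilde S_{r-j}} .
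\]
We have $\alpha_i=1$ for $i>0$. The number $\alpha_0\ge1$ depends on $y$ and
on $(J_x)_{x<0}$ and satisfies, for every $\nu\ge0$,
\begin{equation}\label{alpha}
 \frac1{A_\nu^{-1}+y^2B_\nu}\le\alpha_0\le A_\nu+\frac1{y^2B_\nu}.
\end{equation}
\end{proposition}

\noindent Section~\ref{s:green} contains the proof. Averaging \eqref{formula}
leads to our first main result.

\begin{theorem}\label{t:zz}
Assume \eqref{ass}. Then
\[
 \lim_{r\to\infty,\ r\text{ odd}}r^2\,\E\bigl[G_3(r)\bigr]=-\frac1{12}.
\]
\end{theorem}

\noindent We prove this in Section~\ref{s:zz}.

The limit does not depend on the law of $J_0$. Without disorder,
$G_3(r)=-1/(\pi r)^2$ for odd $r$ \cite{LSM}. Thus arbitrarily weak disorder
changes the amplitude from $1/\pi^2$ to $1/12$.

The following heuristic explains the exponent. The quantity
$(\sum_{k=0}^ne^{-2S_{2k}})^{-1}$ is the conditional survival probability of a
critical branching process in random environment with geometric offspring laws.
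Its mean has order $n^{-1/2}$ by Kozlov (1976) \cite{Ko}, as in the critical
regime of \cite{BH}. For $u_r$ to be of order one, four such processes have to
survive for a time of order $r$, one on each side of $0$ and of $r$. The proof
follows this picture by weighting the environment with two-sided survival
probabilities.

The exponent $2$ is due to Fisher \cite{Fi}. Igl\'oi, Juh\'asz and Rieger
\cite{IJR} rederived it by a scaling argument based on surviving walks. The
value $-1/12$ was obtained by Hoyos et al.\ \cite{HVLM} from the decimation
procedure and tested numerically. None of these derivations is a proof. Earlier
rigorous work concerns the density of states at zero energy \cite{Dy,KV}, and
localization for chains in a random field \cite{KP,HSS}. The relation between
decimation and the extrema of the walk is described in \cite{LMF}. It has been
justified for diffusion in a Brownian potential \cite{Ch} and for the continuum
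random field Ising chain \cite{CGH}; see \cite{CGG} for the related Lyapunov
exponents. We know of no earlier proof of the exponent or of the amplitude.

We now turn to $G_1$. It is a fermionic determinant whose size grows with $r$,
and we have no formula like \eqref{formula} for it. Instead we use a
deterministic inequality. Let $a<0<b$ be integers and $m\ge0$. We call $(a,b)$
an \emph{ascending screen with margin $m$} if $a$ is even, $b$ is odd and
\[
 S_b\ge\max_{[a,0]}S+m,\qquad S_a\le\min_{[0,b]}S-m .
\]
We call it a \emph{descending screen with margin $m$} if $a$ is odd, $b$ is
even and these inequalities hold for $-S$. Let $Q_n$ be the infimum of $1$ and
of the numbers $(b-a)e^{-m}$ over all screens contained in $[-n,n]$. Let $Q_n'$
be the same function of the shifted couplings $(J_{r+x})_{x\in\Z}$.

\begin{lemma}\label{l:screen}
Assume \eqref{ass}. Let $r\ge3$ and $n=\lfloor r/3\rfloor$. Then almost surely
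\[
 |G_3(r)|\le(-1)^rG_1(r)\le\tfrac14\,Q_nQ_n'
 \qquad\text{and}\qquad
 |G_1(r-1)|\ge\tfrac1{\sqrt5}\,J_{r-1}\,|G_1(r)| .
\]
\end{lemma}

\noindent The proof is in Section~\ref{s:screen}. We write $f\asymp g$ if $f/g$
lies between two positive constants for all large $r$.

\begin{theorem}\label{t:xx}
Assume \eqref{ass} and $\E|\log J_0|^5<\infty$. Then
\[
 (-1)^r\,\E\bigl[G_1(r)\bigr]\asymp r^{-2}.
\]
\end{theorem}

The next corollary confirms that these means come from rare, strongly
correlated pairs. In particular, all moments decay with the same exponent.

\begin{corollary}\label{c:rare}
Either assume \eqref{ass} and let $i=3$ and $r$ be odd, or make the assumptions
of Theorem~\ref{t:xx} and let $i=1$. Then, for every $p>0$ and every
sufficiently small $\delta>0$,
\[
 \E\bigl[|G_i(r)|^p\bigr]\asymp r^{-2}\qquad\text{and}\qquad
 \P\bigl(|G_i(r)|\ge\delta\bigr)\asymp r^{-2}.
\]
\end{corollary}

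\noindent Both statements are proved in Section~\ref{s:xx}. We do not determine
the transverse amplitudes. Our proofs use the free fermion structure, so they
do not cover the Heisenberg chain, for which the same exponent is predicted.

Below, $c$ and $C$ denote positive constants that may change from line to line.
They depend only on the law of $J_0$ and, where it occurs, on $p$.

\section{The Green function and the exponential functional}\label{s:green}

\begin{proof}[Proof of Proposition~\ref{p:formula}]
Let $\h$ be the Jacobi matrix on $\ell^2(\Z)$ with zero diagonal and
$\h_{x,x+1}=J_x$. Its restriction $\h_N$ to $\{-2N,\dots,2N-1\}$ is invertible.
By the Jordan--Wigner transformation \cite{LSM}, $\mathcal H_N$ has a unique
ground state, the quasi-free state with one-particle projection
$\frac12(1-\sgn\h_N)$. By Wick's rule,
$\la s_0^3s_r^3\ra_N=-\frac14(\sgn\h_N)_{0r}^2$, and $\la s_0^1s_r^1\ra_N$ is a
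fixed polynomial in finitely many entries of $\sgn\h_N$.

A solution of $\h\phi=0$ has modulus proportional to $e^{-S_x}$ on the even
sites and to $e^{S_x}$ on the odd sites. Since $S$ oscillates, $0$ is almost
surely not an eigenvalue of $\h$. Hence $\sgn\h_N\to\sgn\h$ strongly, and the
limits $G_i(r)$ exist. The entry $(\sgn\h)_{0r}$ vanishes for even $r$. For odd
$r$ we put $u_r:=|(\sgn\h)_{0r}|\le1$ and note that
\[
 (\sgn\h)_{0r}=\frac2\pi\int_0^\infty\Bigl(\frac{\h}{\h^2+y^2}\Bigr)_{0r}dy
 =\frac2\pi\int_0^\infty(\h-iy)^{-1}_{0r}\,dy .
\]

Write $i/y_x$ for the $(x,x)$ entry of $(\h_{(-\infty,x]}-iy)^{-1}$. Then
$y_x>0$ and $y_x=y+J_{x-1}^2/y_{x-1}$. Put $\alpha_0:=y_0/y\ge1$. By the Schur
complement formula, the block of $(\h-iy)^{-1}$ on $[0,r]$ is the inverse of
$\h_{[0,r]}-iy\operatorname{diag}(\alpha_0,1,\dots,1,\tilde\alpha_0)$. Expand
the determinant of this matrix over the matchings of the path $[0,r]$. All
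terms have the sign $(-1)^{(r+1)/2}$. The perfect matching has weight
$\prod_{x\text{ even}}J_x^2$. Any other matching is determined by its unmatched
sites $i_1<j_1<\dots<i_k<j_k$, which are alternately even and odd. Its weight
relative to the perfect matching is $\prod_lv_{i_lj_l}$. The $(0,r)$ cofactor
is $\pm\prod_{x=0}^{r-1}J_x$. So Cramer's rule gives
$(\h-iy)^{-1}_{0r}=\pm e^{S_r}/D(y)$ with a sign that does not depend on $y$.
This proves \eqref{formula}.

For even $x$ put $U_x:=e^{-2S_x}y_x/y$, so that $U_0=\alpha_0$. With
$\varphi_\lambda(t):=(t^{-1}+\lambda)^{-1}$, two steps of the recursion read
\[
 U_x=e^{-2S_x}+\varphi_{\lambda_x}(U_{x-2}),\qquad
 \lambda_x:=y^2e^{2S_{x-1}}.
\]
These maps are increasing and satisfy
$\varphi_\lambda\circ\varphi_\mu=\varphi_{\lambda+\mu}$,
$\varphi_\lambda\le1/\lambda$ and
$\varphi_\lambda(s+t)\le s+\varphi_\lambda(t)$. Iterate the recursion over the
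sites of $[-\nu,0]$. Moving all additive terms inside the maps gives
$U_0\ge\varphi_{y^2B_\nu}(A_\nu)$. Moving them all outside gives
$U_0\le A_\nu+1/(y^2B_\nu)$.
\end{proof}

Until the end of Section~\ref{s:zz}, $r$ is odd and $H:=S_r$. We define the
two-sided survival weight
\[
 W(\nu,n):=\Bigl(\sum_{-\nu\le x\le n,\ x\text{ even}}e^{-2S_x}\Bigr)^{-1}\le1.
\]

\begin{lemma}\label{l:det}
\textup{(a)} We have $u_r\le\exp(\min_{[0,r]}S)$ and
$u_r\le\exp(\min_{[0,r]}\tilde S)$.

\textup{(b)} Let $0\le n<r/2$ and $0\le\nu,\tilde\nu\le r$. Suppose that
$S\le H/2$ on $[-\nu,0]$ and $\tilde S\le H/2$ on $[-\tilde\nu,0]$. Put
$W=W(\nu,n)$ and $\tilde W=\tilde W(\tilde\nu,n)$, and let $\mathcal Y$ be the
set of $y>0$ with $y^2A_\nu B_\nu\le1$ and
$y^2\tilde A_{\tilde\nu}\tilde B_{\tilde\nu}\le1$. Then
\begin{equation}\label{dom}
 D(y)\ge1+\frac{y^2e^{2H}}{4W\tilde W}\quad\text{for }y\in\mathcal Y,\qquad
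 \frac2\pi\int_{\mathcal Y^c}\frac{e^H}{D(y)}\,dy\le3\sqrt r\,e^{-H/2}.
\end{equation}
In particular $u_r\le2(W\tilde W)^{1/2}+3\sqrt r\,e^{-H/2}$.
\end{lemma}

\begin{proof}
(a) Let $i$ be an even site at which $S$ is minimal on $[0,r]$. Insert
$D\ge1+v_{ir}\ge1+y^2e^{2(H-S_i)}$ into \eqref{formula}. The second bound is
symmetric.

(b) On $\mathcal Y$, \eqref{alpha} gives $\alpha_0\ge A_\nu/2$ and
$\tilde\alpha_0\ge\tilde A_{\tilde\nu}/2$. Summing $v_{ij}$ over $i\le n$ and
$j\ge r-n$ proves the first inequality. If $y^2A_\nu B_\nu>1$, then
$\alpha_0\ge1/(2y^2B_\nu)$, and $B_\nu\le re^H$. The same holds with tildes.
So on $\mathcal Y^c$ we have
$D\ge v_{0r}\ge\max\{e^H/(2r),\,y^2e^{2H}\}$. Bound the maximum from below by
the average and integrate.
\end{proof}

\section{Asymptotic behavior of the longitudinal correlation}\label{s:zz}

\subsection{General results}

We use three estimates for $S$. They hold for the increments from any starting
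site and in either direction. For $k\ge0$, $n\ge1$ and $t\ge1$,
\begin{align}
 \P\bigl(\min\nolimits_{[0,n]}S\ge-k\bigr)&\le C(1+k)\,n^{-1/2},\label{R1}\\
 \P\bigl(\max\nolimits_{[0,n]}S-\min\nolimits_{[0,n]}S\le t\bigr)
   &\le Ce^{-cn/t^2},\label{R2}\\
 \P\bigl(\exists\,x\le n:\ S_x>t,\ \min\nolimits_{[0,x]}S\ge-k\bigr)
   &\le C(1+k)\sqrt n\,t^{-2}.\label{R3}
\end{align}
The first is Kozlov's bound \cite{Ko}, applied to the centered walk
$(S_{2x})_x$. The second follows from the central limit theorem on blocks of
length of order $t^2$. For the third, let $\tau$ be the first time at which
$S<-k$. The sequence $\E S_x$ is bounded, and the martingale $S_x-\E S_x$
stopped at $n\wedge\tau$ has second moment
$\varsigma^2\E[n\wedge\tau]\le C(1+k)\sqrt n$ by \eqref{R1}. Now use Doob's
inequality.

Let $S^{(r)}(t):=S_{rt}/(\varsigma\sqrt r)$ for $t\in\R$. We equip $C(\R)$ with
locally uniform convergence. Let $\mathbb M_{s,t}$ be the law of a two-sided
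path whose sides are independent Brownian meanders of lengths $s$ (left) and
$t$ (right), continued by independent Brownian motions. We use the following
theorem of Denisov \cite{De}. Let $g$ be the place of the minimum of a Brownian
motion $X$ on $[a,b]$. Then $g$ has the arcsine density
$\pi^{-1}((g-a)(b-g))^{-1/2}$, and given $g$ the path
$\theta_gX:=X(g+\cdot)-X(g)$ has law $\mathbb M_{g-a,b-g}$.

The next lemma is the analogue of conditioning on survival. The use of
stationary increments to average a reciprocal exponential functional goes back
at least to Molchan \cite{Mo}.

\begin{lemma}\label{l:palm}
Let $\eps>0$ and $n=\lfloor\eps r\rfloor$. For every bounded continuous
$F\colon C(\R)\to\R$,
\[
 \lim_{r\to\infty}r\,\E\bigl[W(n,n)F(S^{(r)})\bigr]
 =\frac2{\pi\eps}\,\mathbb M_{\eps,\eps}[F].
\]
\end{lemma}

\begin{proof}
We may assume $F\ge0$. For an interval $I$, let $\pi_I$ be the probability
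measure on the even sites of $I$ with weights proportional to $e^{-2S_x}$. Fix
$\delta\in(0,\eps)$ and let $\Lambda$ be the set of even sites in
$[0,\delta r]$. By translation invariance,
\[
 |\Lambda|\;\E\bigl[W(n,n)F(S^{(r)})\bigr]
 =\E\sum_{x\in\Lambda}\pi_{[x-n,x+n]}(x)\,F(\theta_{x/r}S^{(r)}).
\]
The weight $\pi_I(x)$ decreases when $I$ grows. So the right-hand side lies
between the two expressions obtained by replacing $[x-n,x+n]$ with
$[-n,n+\delta r]$ and with $[-n+\delta r,n]$.

By Donsker's theorem and Skorohod's representation we may assume that $S^{(r)}$
converges almost surely to a Brownian motion $X$. After rescaling, each of the
two measures then converges to the point mass at the unique minimizer $g$ of
$X$ on $[-\eps,\eps+\delta]$, respectively on $[-\eps+\delta,\eps]$. Hence the
two bounds converge to $\E[F(\theta_gX);\,g\in[0,\delta]]$. By Denisov's
theorem, both limits equal
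$\frac{\delta}{\pi\eps}(\mathbb M_{\eps,\eps}[F]+o(1))$ as $\delta\to0$. Since
$|\Lambda|\sim\delta r/2$, the claim follows.
\end{proof}

\subsection{A priori estimates}

For $\eps\in(0,\frac12)$ and $n=\lfloor\eps r\rfloor$ define the event
\[
 \mathcal G:=\Bigl\{H\ge r^{1/3},\ \ \max_{[-n,0]}S\le H/2,\ \
 \max_{[-n,0]}\tilde S\le H/2\Bigr\}.
\]
Let $\omega:=1+|\log J_{r-1}|=1+\tilde S_1$. This weight is needed only in
Section~\ref{s:xx}.

\begin{lemma}\label{l:apriori}
For every $p>0$ we have $\E[\omega u_r^p]\le Cr^{-2}$. Moreover,
$\limsup_{r\to\infty}r^2\,\E[u_r^2;\mathcal G^c]\le C\sqrt\eps$ with $C$
independent of $\eps$.
\end{lemma}

\begin{proof}
Let $m_1:=-\min(\min_{[0,r]}S,\ \min_{[0,r]}\tilde S)$. Then
$-m_1\le S\le H+m_1$ on $[0,r]$, and $u_r\le e^{-m_1}$ by
Lemma~\ref{l:det}(a). If $H<r^{1/3}$, then either $u_r\le e^{-r^{1/3}}$, or $S$
stays in an interval of length $3r^{1/3}$. By \eqref{R2} and the
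Cauchy--Schwarz inequality, the event $\{H<r^{1/3}\}$ therefore contributes
$o(r^{-2})$ to both expectations. We restrict all expectations below to
$\{H\ge r^{1/3}\}$.

Let $\nu$ be the largest integer in $[0,r]$ such that $S\le H/2$ on
$[-\nu,0]$. Put $m_2:=-\min_{[-\nu,0]}S$ and
$m:=\max(m_1,m_2,\tilde m_2)$. Since $W(\nu,0)\le e^{-2m_2}$,
Lemma~\ref{l:det} gives
\begin{equation}\label{um}
 u_r\le2e^{-m}+3\sqrt r\,\exp(-r^{1/3}/2).
\end{equation}

Let $k\ge1$ and condition on $J_0,\dots,J_{r-1}$. Then $(\nu,m_2)$ and
$(\tilde\nu,\tilde m_2)$ are independent and have the same law. Write
$\xi:=1+r/H^2$. By \eqref{R1} and \eqref{R3}, the conditional probabilities
satisfy
\begin{equation}\label{outer}
 \P(m_2\le k\,|\,\cdot)\le Ck\,r^{-1/2}\xi,\qquad
 \P(m_2\le k,\ \nu<n\,|\,\cdot)\le Ck\sqrt\eps\,r^{-1/2}\xi .
\end{equation}

Next split $[0,r]$ into thirds. On $\{m_1\le k,\ H\le t\}$ we have $S\ge-k$ on
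the first third and $\tilde S\ge-k$ on the last third (read from $r$). On the
middle third, $S$ oscillates by at most $t+2k$. These three events are
independent. For the last one we condition on $\tilde S_1$, and \eqref{R1}
gives the bound $C\,\E[\omega(k+\omega)]r^{-1/2}\le Ckr^{-1/2}$. Thus
\[
 \E[\omega;\ m_1\le k,\ H\le t]\le Ck^2r^{-1}\exp\bigl(-cr/(k^2t^2)\bigr),
 \qquad t\in[1,\infty].
\]
Integrating this tail bound yields $\E[\omega\xi^2;\,m_1\le k]\le Ck^6r^{-1}$.
Together with \eqref{outer} we obtain
\[
 \E[\omega;\,m\le k]\le Ck^8r^{-2},\qquad
 \P(m\le k,\ \nu\wedge\tilde\nu<n)\le Ck^8\sqrt\eps\,r^{-2}.
\]
Multiply by $e^{-p(k-1)}$, sum over $k$ and use \eqref{um}.
\end{proof}

\subsection{The main term}

Fix $\eps\in(0,\frac12)$. For $w\in C(\R)$ with $w(0)=0$ put
$\tilde w(t):=w(1)-w(1-t)$. Let $\P_\eps$ be the following law of $w$. The
restrictions of $w$ and $\tilde w$ to $[-\eps,\eps]$ consist of four
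independent meanders started at $0$, and elsewhere $w$ has independent Brownian
increments. We define two events.
\begin{itemize}
\item $\Gamma$: both $w$ and $\tilde w$ are smaller than $w(1)/2$ on
$[-\eps,0]$.
\item $\mathcal E$: we have $0<w<w(1)$ on $(0,1)$, and both $t\mapsto w(-t)$
and $t\mapsto\tilde w(-t)$, $t>0$, exceed $w(1)$ before they return to $0$.
\end{itemize}
In the language of \cite{LMF}, $\mathcal E$ says that the decimation procedure
pairs $0$ with $1$.

\begin{lemma}\label{l:main}
We have $\displaystyle\lim_{r\to\infty}r^2\,\E[u_r^2;\mathcal G]
=\kappa_\eps:=\frac4{\pi^2\eps^2}\,\P_\eps(\Gamma\cap\mathcal E)$.
\end{lemma}

\begin{proof}
Take $\nu=\tilde\nu=n$ in Lemma~\ref{l:det}(b). The weights $W=W(n,n)$ and
$\tilde W$ depend on disjoint sets of couplings. Let $\P_r$ be the probability
measure with density proportional to $W\tilde W$. By Lemma~\ref{l:palm} and
Donsker's theorem, $r^2\E[W\tilde W]\to4/(\pi\eps)^2$, and the law of $S^{(r)}$
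under $\P_r$ converges weakly to $\P_\eps$.

In \eqref{formula} we substitute $y=\eta\,e^{-H}(W\tilde W)^{1/2}$. By
\eqref{dom}, on $\mathcal G$,
\[
 u_r=(W\tilde W)^{1/2}I_r+O\bigl(\sqrt r\,e^{-r^{1/3}/2}\bigr),\qquad
 I_r:=\frac2\pi\int_0^\infty\frac{\mathbf 1_{\mathcal Y}(y)}{D(y)}\,d\eta,
\]
and the integrand is at most $(1+\eta^2/4)^{-1}$. It therefore suffices to show
that the $\P_r$-expectation of $I_r^2\mathbf 1_{\mathcal G}$ converges to
$\P_\eps(\Gamma\cap\mathcal E)$.

By Skorohod's representation we may assume that $S^{(r)}\to w$ almost surely.
Then $\mathbf 1_{\mathcal G}\to\mathbf 1_\Gamma$ almost surely. We work on
$\Gamma$ and fix $\eta>0$. Since $w\ge0$ and $\tilde w\ge0$ on $[-\eps,\eps]$,
we have $W\tilde W=e^{o(\sqrt r)}$. Hence
\[
 y^2e^{2H}=e^{o(\sqrt r)}\qquad\text{and}\qquad
 y^2A_nB_n\le e^{-H+o(\sqrt r)}\to0,
\]
and likewise with tildes. So $y\in\mathcal Y$ eventually. We claim that
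$D(y)\to1+\eta^2$ on $\mathcal E$ and that $D(y)\to\infty$ almost surely off
$\mathcal E$. By dominated convergence this gives
$I_r\to\mathbf 1_{\mathcal E}$ and proves the lemma.

Suppose that $\mathcal E$ occurs. Choose $t>\eps$ such that $w>0$ on $[-t,0)$
and $\max_{[-t,0]}w>w(1)$, and let $l=\lfloor tr\rfloor$. Then $A_l=A_n+o(1)$
and $y^2B_l\to\infty$. Use the lower bound in \eqref{alpha} with $\nu=n$ and
the upper bound with $\nu=l$. As $A_n\ge1$, this gives $\alpha_0\sim A_n$.
Likewise $\tilde\alpha_0\sim\tilde A_n$. Let $\Sigma_1$ be the sum of the
$v_{ij}$ with $i\le n$ and $j\ge r-n$, and let $\Sigma_2$ be the sum of the
others. Then
\[
 \Sigma_1\sim\frac{y^2e^{2H}}{W\tilde W}=\eta^2 .
\]
The paths $w$ and $\tilde w$ are nonnegative on $[0,1]$ and bounded away from
$0$ on $[\eps,1]$. So every term of $\Sigma_2$ is at most $e^{-c'\sqrt r}$ for
some $c'=c'(w)>0$ and all large $r$, and $\Sigma_2\to0$. Each product in
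\eqref{formula} contains at most one factor from $\Sigma_1$. Hence
$1+\Sigma_1\le D\le(1+\Sigma_1)e^{\Sigma_2}$, and $D\to1+\eta^2$.

Suppose that $\mathcal E$ fails. Up to a null set, and possibly after
exchanging $w$ and $\tilde w$, one of two cases occurs. In the first case,
$w(t)<0$ for some $t\in(0,1)$. For even $i\sim tr$ we then have
$D\ge v_{ir}\ge y^2e^{2H}e^{-2S_i}\to\infty$. In the second case, there is
$t>0$ with $\min_{[-t,0]}w<0$ and $\max_{[-t,0]}w<w(1)$. With
$l=\lfloor tr\rfloor$, \eqref{alpha} then gives
\[
 D\ge v_{0r}\ge\tfrac12\min\bigl\{y^2e^{2H}A_l,\ e^{2H}/B_l\bigr\}\to\infty .
 \qedhere
\]
\end{proof}

\subsection{The constant}

\begin{proof}[Proof of Theorem~\ref{t:zz}]
By Proposition~\ref{p:formula} and Lemmas~\ref{l:apriori} and~\ref{l:main}, it
remains to show that $\kappa_\eps\to1/3$ as $\eps\to0$.

Let $\n$ be It\^o's measure of positive Brownian excursions $e$, with lifetime
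$\zeta$. We normalize it by $\n(\max e>z)=1/z$. The following facts are
standard \cite[Chapter~XII]{RY}. First, $\n(\zeta>\eps)=(2/(\pi\eps))^{1/2}$.
Second, under $\n(\,\cdot\mid\zeta>\eps)$ the path is a meander of length
$\eps$, continued as a Brownian motion until it hits $0$. Third, if $p^z_t$ is
the Brownian transition density killed outside $(0,z)$, then
\[
 \n\bigl(e_t\in dx,\ \zeta>t,\ \max\nolimits_{[0,t]}e<z\bigr)
 =\partial_1p^z_t(0,x)\,dx .
\]

Under $\P_\eps$ the four paths $w|_{[0,1/2]}$, $\tilde w|_{[0,1/2]}$,
$w(-\cdot)|_{[0,\infty)}$ and $\tilde w(-\cdot)|_{[0,\infty)}$ are independent.
Also $w(1)=w(\frac12)+\tilde w(\frac12)$ and
$4/(\pi\eps)^2=\n(\zeta>\eps)^4$. Integrating over $z=w(1)$, we obtain
$\kappa_\eps=\int_0^\infty\rho(z)\,\ell_\eps(z)^2\,dz$, where
\begin{align*}
 \ell_\eps(z)&:=\n\bigl(\max\nolimits_{[0,\eps]}e<z/2,\ \max e>z\bigr),\\
 \rho(z)&:=\int_0^z\partial_1p^z_{1/2}(0,x)\,\partial_1p^z_{1/2}(0,z-x)\,dx
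 =-\partial_1\partial_2p^z_1(0,z).
\end{align*}
The last step uses reflection symmetry and the Chapman--Kolmogorov equation.
As $\eps\downarrow0$, $\ell_\eps(z)$ increases to $1/z$. By scaling,
$\rho(z)=z^{-3}k(z^{-2})$ with $k(t):=-\partial_1\partial_2p^1_t(0,1)$.
Therefore
\[
 \lim_{\eps\to0}\kappa_\eps=\int_0^\infty z^{-5}k(z^{-2})\,dz
 =\frac12\int_0^\infty t\,k(t)\,dt .
\]
For $x\le x'$ and $\mu=\sqrt{2\lambda}$, the Green function of the unit
interval is
\[
 \int_0^\infty e^{-\lambda t}p_t^1(x,x')\,dt
 =\frac{2\sinh(\mu x)\sinh(\mu(1-x'))}{\mu\sinh\mu}.
\]
Hence $\int_0^\infty e^{-\lambda t}k(t)\,dt=2\mu/\sinh\mu
=2-\frac23\lambda+O(\lambda^2)$. This gives $\int_0^\infty tk(t)\,dt=2/3$, and
the limit is $1/3$.
\end{proof}

\section{Proof of Lemma~\ref{l:screen}}\label{s:screen}

We work at a finite inverse temperature $\beta$ and let first $\beta\to\infty$
and then $N\to\infty$. By Trotter's formula, a ferromagnetic Ising chain in a
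transverse field is a limit of classical Ising ferromagnets. It therefore
inherits the following properties from them \cite[Chapter~3]{FV}, \cite{GHS}.
\begin{itemize}
\item (Griffiths) Correlations of the $\sigma^3$ are nonnegative. They increase
with the couplings and with nonnegative longitudinal fields, and
$\la\sigma^3_x\sigma^3_z\ra\ge\la\sigma^3_x\sigma^3_y\ra\la\sigma^3_y\sigma^3_z\ra$.
\item (GHS) If nonnegative longitudinal fields are all multiplied by
$\lambda\ge0$, then $\la\sigma_x^3\ra$ is concave in $\lambda$.
\end{itemize}

\paragraph{Two Ising chains}
We recall the known decoupling of the XX chain \cite{PS,Fi}. Rotate the spins
at odd sites by $\pi$ about the third axis. This multiplies $G_1(r)$ by
$(-1)^r$, leaves $G_3(r)$ unchanged, and turns $4\mathcal H_N$ into
$-\sum_xJ_x(\tau^0_x+\tau^1_x)$. Here, for $e\in\{0,1\}$,
\[
 \tau^e_x:=\sigma^2_x\sigma^2_{x+1}\ \text{ if }x\equiv e,\qquad
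 \tau^e_x:=\sigma^1_x\sigma^1_{x+1}\ \text{ if }x\not\equiv e\pmod2 .
\]
These operators square to $1$. The pairs $\tau^e_x,\tau^e_{x+1}$ anticommute
and all other pairs commute. Every nontrivial product of distinct $\tau$'s has
trace zero. These properties determine the normalized trace of every word in
the $\tau$'s. They also hold for the operators that multiply $-J_x$ in two
independent Ising chains
\[
 \mathcal K_e=-\sum_{x\equiv e}J_x\sigma^1_x
 -\sum_{x\not\equiv e}J_x\sigma^3_{x-1}\sigma^3_{x+1},\qquad e\in\{0,1\},
\]
where the spins of $\mathcal K_e$ carry labels of parity $e$. Since
$\sigma^1_0\sigma^1_r=\prod_e\prod_{0\le x<r,\,x\not\equiv e}\tau^e_x$, we get
\begin{equation}\label{ising}
 4(-1)^rG_1(r)=\lim\ \la\sigma^3_{x_0}\sigma^3_{x_0'}\ra_{\mathcal K_0}\,
 \la\sigma^3_{x_1}\sigma^3_{x_1'}\ra_{\mathcal K_1},
\end{equation}
where $x_e\in\{-1,0\}$ and $x'_e\in\{r-1,r\}$ have parity $e$.

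\paragraph{The lower bounds}
Choose a basis in which $\sigma^2$ is diagonal and $\sigma^1$ has nonnegative
entries. The rotated Gibbs operator then has nonnegative entries. The entries
of $\sigma^3_0\sigma^3_r$ have the same moduli as those of
$\sigma^1_0\sigma^1_r$. Hence $|G_3(r)|\le(-1)^rG_1(r)$.

If $r$ is replaced by $r-1$ in \eqref{ising}, then the only change is that the
label $r$ becomes $r-2$. By Griffiths' inequalities, the ratio of the new
product to the old one is at least $\la\sigma^3_{r-2}\sigma^3_r\ra$, and this
is at least its value when the two spins are isolated. As $\beta\to\infty$,
that value tends to
$J_{r-1}(J_{r-1}^2+(J_{r-2}+J_r)^2)^{-1/2}\ge J_{r-1}/\sqrt5$.

\paragraph{The magnetization under plus boundary conditions}
Consider an Ising chain with spins $1,\dots,k$ and transverse fields $g_l>0$.
Let $\kappa_l$ be the coupling between $l$ and $l+1$, and fix the outer spins
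$0$ and $k+1$ to be $+1$. We claim that its ground state satisfies
\begin{equation}\label{plus}
 \la\sigma^3_i\ra^+\le\sum_{l\le i}\ \prod_{t=l}^k\frac{\kappa_t}{g_t}
 +\sum_{l\ge i}\ \prod_{t=1}^l\frac{\kappa_{t-1}}{g_t}.
\end{equation}
Let $\mathcal K$ be the Hamiltonian without the two boundary terms. Let
$\Omega$ be its real normalized ground state, with energy $E_0$. The GHS
inequality bounds the magnetization by its linear response, so
\[
 \la\sigma^3_i\ra^+\le
 2\kappa_k\la\sigma^3_i\Omega,(\mathcal K-E_0)^{-1}\sigma^3_k\Omega\ra
 +2\kappa_0\la\sigma^3_i\Omega,(\mathcal K-E_0)^{-1}\sigma^3_1\Omega\ra .
\]
We invert $\mathcal K-E_0$ with the zero mode that Peschel \cite{Pe} used for
the boundary magnetization. Put $P_l:=\sigma^3_l\prod_{t>l}\sigma^1_t$,
$P_0:=0$ and $R_l:=\sigma^1_lP_l$. Then
\[
 [\mathcal K,R_l]=-2g_lP_l+2\kappa_{l-1}P_{l-1}.
\]
With $c_l:=\prod_{t=l}^k\kappa_t/g_t$ the sum telescopes to
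$[\mathcal K,\sum_lc_lR_l]=-2\kappa_k\sigma^3_k$. The vectors $R_l\Omega$ are
odd under the global spin flip and hence orthogonal to $\Omega$. So the first
term above equals $-\sum_lc_l\la\Omega,\sigma^3_iR_l\Omega\ra$. For $l>i$ the
matrix $\sigma^3_iR_l$ is real and antisymmetric, and its expectation vanishes.
For $l\le i$ the expectation has modulus at most $1$. The second term is the
mirror image of the first. This proves \eqref{plus}.

\paragraph{The upper bound}
Let $(a,b)$ be an ascending screen with margin $m$. Apply \eqref{plus} to the
spins of $\mathcal K_1$ with labels in $(a,b)$, which include $x_1=-1$. With
$l$ running over odd labels, it reads
\[
 \la\sigma^3_{-1}\ra^+\le\sum_{a<l\le-1}e^{S_l-S_b}
 +\sum_{-1\le l<b}e^{S_a-S_{l+1}}\le(b-a)e^{-m}.
\]
A descending screen gives the same bound for the spin $x_0=0$ of
$\mathcal K_0$. The same statements hold around the site $r$.

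Choose at most one screen within distance $n$ of $0$ and at most one within
distance $n$ of $r$. In both factors of \eqref{ising}, fix all spins outside
the corresponding windows to be $+1$. By Griffiths' inequality this can only
increase the product, and it decouples the two windows. Optimizing over the
screens gives $4(-1)^rG_1(r)\le Q_nQ_n'$. \qed

\section{The transverse correlation}\label{s:xx}

There is no screen with a large margin only if the ranges of the walk to the
left and to the right of $0$ grow in almost the same way. We show that this has
probability about $1/4$ each time the range doubles.

\begin{lemma}\label{l:Q}
Under the assumptions of Theorem~\ref{t:xx}, $\E[Q_n^p]\le C/n$ for all
$n\ge1$ and every $p>0$.
\end{lemma}

\begin{proof}
We may assume $p\le1$. For $j\ge0$ let $T_j^\pm$ be the first time at which the
range of the path $t\mapsto S_{\pm t}$, $t\ge0$, has length $2^j$. Let
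$M_j^\pm$ be the maximum of this path up to that time. Put
\[
 f_j:=M_j^+-M_j^-,\qquad L_j:=\lceil T_j^+\rceil+\lceil T_j^-\rceil .
\]
Let $\mathcal F_j$ be generated by the two paths up to the times
$\lceil T_j^\pm\rceil$. By \eqref{R2}, $\E L_j\le C4^j$.

The two minima also differ by $f_j$. If $f_j>0$, take the first minimizer on
the left and the first maximizer on the right, and round them outwards to
integers. They form an ascending screen with margin $f_j$. If $f_j<0$, we get a
descending screen with margin $|f_j|$ in the same way. Consequently,
\begin{equation}\label{QK}
 Q_n\le V_K:=1\wedge\min_{0\le j\le K}L_je^{-|f_j|}
 \qquad\text{on }\{L_K\le n\}.
\end{equation}

\emph{Step 1: one doubling.} Write $x=2^j$. Call $j$ \emph{regular} if
$|f_j|\le x^{0.9}$ and if the two steps that end at the times
$\lceil T_j^\pm\rceil$ have size at most $x^{0.9}$. We claim that
\begin{equation}\label{quarter}
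 \P(j+1\text{ is regular}\mid\mathcal F_j)\le\tfrac14+Cx^{-0.1}
 \qquad\text{if $j$ is regular}.
\end{equation}
Consider one side. Put $M=M_j^\pm$ and $\Delta=M_{j+1}^\pm-M\in[0,x]$. For
$0<t<x$ we have $\Delta\ge t$ if and only if, after $T_j^\pm$, the path reaches
$M+t$ before it falls below $M+t-2x$. At time $\lceil T^\pm_j\rceil$ the walk
is within $x^{0.9}$ of $M$ or of $M-x$. From then on, its exit time from this
interval of length $2x$ has mean at most $Cx^2$. By Wald's identity, the mean
overshoot is at most
\[
 x^{0.9}+Cx^2\,\E\bigl[|\log J_0|;\ |\log J_0|>x^{0.9}\bigr]\le Cx^{0.9}.
\]
Optional stopping now shows that $\P(\Delta\ge t\mid\mathcal F_j)$ equals
$1-t/(2x)$ or $1/2-t/(2x)$, respectively, up to $O(x^{-0.1})$.

Thus the conditional distribution function of $\Delta$ is uniformly within
$Cx^{-0.1}$ of that of an equal mixture of a point mass and the uniform law on
$[0,x]$. The two sides are conditionally independent. The difference of two
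independent such mixtures has one atom of mass $1/4$, and otherwise a density
bounded by $1/x$. Since $f_{j+1}=f_j+\Delta^+-\Delta^-$, this proves
\eqref{quarter}.

\emph{Step 2: many doublings.} Let $Y_0:=1$. For $j\ge1$ let $Y_j$ be the sum
of $(L_j\exp(-2^{0.9j}))^p$ and of the indicator that one of the two final
steps exceeds $2^{0.9j}$. Then $Y_j$ is $\mathcal F_j$-measurable, and
$V_K^p\le Y_j$ if $j\le K$ is not regular. Wald's identity and the fifth moment
give
\[
 \E Y_j\le\bigl(C4^j\exp(-2^{0.9j})\bigr)^p+C4^j\,2^{-4.5j}\le C2^{-2.5j}.
\]
Decompose according to the last index $j\in\{1,\dots,K\}$ that is not regular,
with $j=0$ if there is none. By \eqref{quarter},
\begin{equation}\label{VK}
 \E V_K^p\le\sum_{j=0}^K\E[Y_j]\prod_{i=j+1}^{K-1}
 \bigl(\tfrac14+C2^{-0.1i}\bigr)
 \le C4^{-K}\sum_{j\ge0}2^{-j/2}\le C4^{-K}.
\end{equation}

\emph{Step 3: the spatial cutoff.} Choose $K$ with $4^K\le n<4^{K+1}$. Put
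$L_{-1}:=0$ and $V_{-1}:=1$, and let $\mathcal F_{-1}$ be trivial. Call
$j\le K$ \emph{long} if $L_j-L_{j-1}>n2^{j-K-1}$. By \eqref{R2},
\[
 \P(j\text{ is long}\mid\mathcal F_{j-1})\le C\exp(-c\,2^{K-j}).
\]
If no index is long, then $L_K\le n$. If $j$ is the first long index, then
$L_{j-1}\le n$. So \eqref{QK} and \eqref{VK} give
\[
 \E Q_n^p\le C4^{-K}+C\sum_{j=0}^K4^{-j}\exp(-c\,2^{K-j})\le C4^{-K}\le C/n .
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:xx}]
For $n=\lfloor r/3\rfloor$ the variables $Q_n$ and $Q'_n$ are independent and
have the same law. By Lemmas~\ref{l:screen} and~\ref{l:Q},
\begin{equation}\label{upper}
 \E|G_1(r)|^p\le Cr^{-2}\qquad\text{for every }p>0 .
\end{equation}
For odd $r$, the lower bound follows from $(-1)^rG_1(r)\ge|G_3(r)|$ and
Theorem~\ref{t:zz}. For the even distance $r-1$, Lemma~\ref{l:screen} and
Jensen's inequality give
\[
 4\sqrt5\;\E|G_1(r-1)|\ge\E[J_{r-1}u_r^2]
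 \ge\E[u_r^2]\,\exp\Bigl(-\frac{\E[\omega u_r^2]}{\E[u_r^2]}\Bigr).
\]
The right-hand side is at least $cr^{-2}$ by Theorem~\ref{t:zz} and
Lemma~\ref{l:apriori}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:rare}]
The upper bounds follow from Lemma~\ref{l:apriori}, from \eqref{upper} and from
Markov's inequality. By Theorems~\ref{t:zz} and~\ref{t:xx},
\[
 cr^{-2}\le\E|G_i(r)|\le\sqrt\delta\;\E|G_i(r)|^{1/2}+\P(|G_i(r)|\ge\delta).
\]
For small $\delta$ the first term on the right is at most $cr^{-2}/2$. This
proves the lower bound for the probability, and with it the lower bound for
every moment.
\end{proof}

\end{document}
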